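\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lem}{Lemma}[section]
\newenvironment{stat}[1]{\par\medskip\noindent\textbf{#1:}\ \itshape}{\par\medskip}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Pj}{\mathbb{CP}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\epsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Card}{\operatorname{Card}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Int}{\operatorname{int}}

\title{Measures of maximal entropy on attractors of $\Pj^k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Outside its Julia set, a holomorphic endomorphism of $\Pj^k$ of degree $d$ has entropy at most $\log d^{k-1}$. We describe the ergodic measures which reach this bound on an arbitrary proper attracting set. They are finite in number and hyperbolic, and an attractor carries at most one of them. In particular, every attractor of $\Pj^2$ other than a sink or the whole plane has a unique measure of maximal entropy, which is of saddle type. We also prove that an attractor of any dimension supports a unique normalized invariant current of that dimension.
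\end{abstract}

{\small\noindent\emph{Key Words}: attractor, metric entropy, Lyapunov exponent, positive closed current.}

\section{Introduction}

Let $f$ be a holomorphic endomorphism of $\Pj^k$ of degree $d\geq 2$, with $k\geq 2$. We write $T$ for its Green current and $\JJ$ for the support of its measure of maximal entropy $T^k$ \cite{BD2}. The value $\log d^{k-1}$ is a threshold for the ergodic theory of $f$. An ergodic measure of larger entropy is supported in $\JJ$ \cite{dT1,Di}, and all its Lyapunov exponents are positive \cite{dT2,Du}. Dupont \cite{Du} constructed many such measures, and they have been much studied since, see \cite{UZ,BiD,BH}. Both properties fail at the threshold. This article deals with the measures which lie exactly there, and whose main source is attracting sets.

We recall the definitions. A non-empty open set $U$ is a \emph{trapping region} if $f(\overline U)\subset U$, and $A:=\bigcap_n f^n(U)$ is its \emph{attracting set}. An \emph{$\eta$-chain} is a sequence $x_0,\dots,x_n$, $n\geq 1$, with $\dist(f(x_i),x_{i+1})<\eta$. A compact set is \emph{chain transitive} if, for every $\eta>0$, any two of its points are joined by an $\eta$-chain. An \emph{attractor} is a chain transitive attracting set. A \emph{quasi-attractor} is a chain transitive set which is a decreasing intersection of attracting sets. By an \emph{invariant current} of bidimension $(s,s)$ we mean a positive closed current $S$ with $f_*S=d^sS$.

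The \emph{dimension} of $A$ is the largest $s$ such that $A$ meets $\supp T^s$. It is at most $k-1$ when $A\neq\Pj^k$. Taflin \cite{T2} proved that $f|_A$ has topological entropy $\log d^s$. He also constructed on $A$ an invariant current $\tau$ of bidimension $(s,s)$ such that $\tau\wedge T^s$ has that entropy. The attracting sets of codimension one are thus those which reach the threshold. They are not algebraic in general \cite{JW,FS}.

Two basic questions remain after that construction: is the measure of maximal entropy hyperbolic, and is it unique? As far as we know, they have only been answered under additional assumptions. Dinh \cite{Di} and Taflin \cite{T1} proved hyperbolicity under geometric and contraction conditions on $U$. Daurat and Taflin \cite{DT} proved it for sets of codimension one and of \emph{small topological degree}, a notion from \cite{Da1} which requires the number of preimages in $U$ to grow exponentially more slowly than $d^{(k-1)n}$. Daurat \cite{Da2} obtained uniqueness for sets of that kind in $\Pj^2$. We answer both questions in codimension one, with no assumption on $f$ or $U$. The exponents of a measure are denoted $\lambda_1\geq\dots\geq\lambda_k\geq-\infty$.

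\begin{stat}{Main theorem}
Let $A\neq\Pj^k$ be an attracting set with trapping region $U$. Let $\MM$ be the set of ergodic measures on $A$ of entropy $\log d^{k-1}$.
\begin{enumerate}
\item[\textup{\bf (a)}] Every $\nu\in\MM$ is hyperbolic: $\lambda_{k-1}(\nu)\geq\frac12\log d$ and $\lambda_k(\nu)<0$.
\item[\textup{\bf (b)}] Every $\nu\in\MM$ is equal to $S\wedge T^{k-1}$ for an invariant $(1,1)$-current $S$ supported in $A$.
\item[\textup{\bf (c)}] The set $\MM$ is finite.
\item[\textup{\bf (d)}] A quasi-attractor $A'\subset A$ of topological entropy $\log d^{k-1}$ supports exactly one invariant $(1,1)$-current $\tau$ of mass one, and $\tau\wedge T^{k-1}$ is its only measure of maximal entropy.
\item[\textup{\bf (e)}] If $A$ is an attractor of codimension one and $S$ is any positive closed $(1,1)$-current on $\Pj^k$, then the orbit of $S\wedge T^{k-1}$-almost every point of $U$ equidistributes towards that measure.
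\end{enumerate}
\end{stat}

Item {\bf (a)} applies in particular to the equilibrium measures of \cite{Di,T2} in codimension one. In {\bf (e)} the current $S$ may be a hyperplane, and the deviations are exponentially rare (theorem A below).

In $\Pj^2$, an attracting set of dimension zero is a finite union of sinks \cite{FW}. The other proper attracting sets have entropy $\log d$, and so do their decreasing intersections, by upper semicontinuity of the entropy \cite{N}. The main theorem therefore settles the two questions completely in that case.

\begin{stat}{Corollary 1}
Let $f$ be an endomorphism of $\Pj^2$. Every quasi-attractor of $f$ other than a sink or $\Pj^2$ has a unique measure of maximal entropy. That measure has entropy $\log d$, and $\lambda_1\geq\frac12\log d>0>\lambda_2$.
\end{stat}

The next statement complements the results above the threshold.

\begin{stat}{Corollary 2}
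Let $\nu$ be an ergodic measure with $h_\nu(f)\geq\log d^{k-1}$. Assume that, for some $\eta>0$, no $\eta$-chain goes from $\supp\nu$ to $\JJ$. Then $\nu$ has $k-1$ positive exponents and one negative exponent. There are at most countably many such measures.
\end{stat}

Indeed, the endpoints of the $\eta$-chains starting in $\supp\nu$ form a trapping region which contains $\supp\nu$ and misses $\JJ$. Moreover there are only countably many attracting sets, since each has a trapping region which is a finite union of balls from a countable basis.

The part of the proof which concerns currents works in every dimension.

\begin{stat}{Corollary 3}
Let $A$ be an attractor of dimension $1\leq s\leq k-1$, with trapping region $U$. Then $A$ supports exactly one invariant current $\tau$ of bidimension $(s,s)$ and mass one. For every positive closed current $S$ of bidimension $(s,s)$ and mass one supported in $U$,
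\[ \frac1N\sum_{n=0}^{N-1}d^{-sn}(f^n)_*S\longrightarrow\tau . \]
\end{stat}

In \cite{T2}, convergence for general attracting sets was obtained for continuous forms, which does not rule out other invariant currents. We stress that we prove neither hyperbolicity nor uniqueness of the measure of maximal entropy when $s<k-1$, and that we get no rate in corollary 3.

\section{Structure of the proof of the main theorem}

The proof is divided into four statements. Let $\om$ be the Fubini--Study form of mass one, and set $\om_n:=(f^n)^*\om$. For a function $\varphi$ we set $\varphi_n:=\sum_{j<n}\varphi\circ f^j$. In theorems A, B and C, $U\neq\Pj^k$ is a trapping region with attracting set $A$. We denote by $\II(U)$ the set of invariant $(1,1)$-currents of mass one supported in $\overline U$. It is compact, convex and possibly empty, and its elements are supported in $A$.

The first statement is a large deviation estimate for the volume growth of hypersurfaces.

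\begin{stat}{Theorem A}
Let $K\subset U$ be compact. Let $\varphi$ be a continuous function such that $\int\varphi\, S\wedge T^{k-1}<0$ for every $S\in\II(U)$. There exist $c>0$ and $\kappa<1$ such that, for every $n$ and every positive closed $(1,1)$-current $S$ of mass one on $\Pj^k$,
\[ \int_{K\cap\{\varphi_n\geq0\}}S\wedge\Big(T+d^{-n}\sum_{j=0}^n\om_j\Big)^{k-1}\leq c\,\kappa^n . \]
\end{stat}

The second one is the key point. It says that a weak form of small topological degree always holds. Preimages are counted with multiplicity.

\begin{stat}{Theorem B}
There exists an open set $D$, possibly empty, which contains the support of every $S\in\II(U)$, and which satisfies $f(\overline D)\subset D$, $\overline D\cap\JJ=\emptyset$ and the following properties.
\begin{enumerate}
\item There is a quasi-plurisubharmonic function $u$ such that
\[ \sum_{n\geq0}d^{-(k-1)n}\Card\big(f^{-n}(y)\cap D\big)\leq-u(y)\quad\text{for every } y\in\Pj^k . \]
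\item For every compact set $K\subset U$, there exist a neighbourhood $V$ of $\Pj^k\setminus D$, $c>0$ and $\kappa<1$ such that
\[ d^{-(k-1)n}\int_V\Card\big(f^{-n}(y)\cap K\big)\,\om^k(y)\leq c\,\kappa^n . \]
\end{enumerate}
\end{stat}

Point 1 provides no exponential gap, so the usual entropy estimates, which lose a factor $e^{\eps n}$, cannot be applied. We shall use instead the fact that the poles of $u$ are at most logarithmic, together with an exact computation along return times.

\begin{stat}{Theorem C}
Let $\nu$ be an ergodic measure on $A$ with $h_\nu(f)\geq\log d^{k-1}$. Then $\lambda_k(\nu)<0$, and $\nu=S\wedge T^{k-1}$ for some $S\in\II(U)$.
\end{stat}

This gives {\bf (b)} and the second half of {\bf (a)}. For the first half we use the inequality of de Th\'elin \cite{dT2}, in the form proved by Dupont \cite[theorem D]{Du}, which allows infinite exponents. It states that
\[ h_\nu(f)\leq\log d^i+2\sum_{j>i}\max(\lambda_j,0) \]
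whenever $\lambda_i>\lambda_{i+1}$, and for $i=0$ it is Ruelle's inequality. Let $i\leq k-2$ be the number of exponents larger than $\lambda_{k-1}$. Since $\lambda_k<0$, we get $(k-1-i)\log d\leq2(k-1-i)\max(\lambda_{k-1},0)$, as desired.

\begin{stat}{Theorem D}
Let $1\leq s\leq k-1$.
\begin{enumerate}
\item Let $D$ be a trapping region such that $\overline D\cap\supp T^{s+1}=\emptyset$ and
\begin{equation}\label{summ}
\sum_{n\geq0}d^{-sn}\int_D\om_n^{s+1}\wedge\om^{k-s-1}<\infty .
\end{equation}
Then the invariant currents of bidimension $(s,s)$ supported in $D$ span a space of finite dimension. Two of them are equal if they have mass one and are supported in the same chain transitive compact set.
\item Every attractor of dimension $s$ has a trapping region of that kind.
\end{enumerate}
\end{stat}

Corollary 3 follows, since the cluster values of the averages are invariant currents supported in $A$.

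Let us complete the proof of the main theorem. Since $u$ is integrable, the set $D$ of theorem B satisfies (\ref{summ}) with $s=k-1$. Hence $\II(U)$ has finite dimension, and by {\bf (b)} so does the span of $\MM$. Distinct ergodic measures are linearly independent, which proves {\bf (c)}.

For {\bf (d)}, note that $A'$ carries an ergodic measure of maximal entropy \cite{N}. Let $\nu$ be any such measure. We apply {\bf (b)} to a sequence of attracting sets decreasing to $A'$ and take a cluster value. This gives $\nu=S\wedge T^{k-1}$ with $S$ invariant, of mass one and supported in $A'$. That current is unique by theorem D.

Finally, under the assumption of {\bf (e)} we have $\II(U)=\{\tau\}$. Set $\nu=\tau\wedge T^{k-1}$. We apply theorem A to $\pm(\psi-\int\psi\,d\nu)-\eps$ for continuous functions $\psi$, and conclude by the Borel--Cantelli lemma.

Section 3 collects the tools on currents. Theorems A, B, C and D are proved in that order in sections 4 to 7. The letter $c$ stands for positive constants whose value is unimportant.

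\section{Currents and their regularization}

The following facts can be found in \cite{DS}. We have $T=\om+dd^cg$ with $g$ continuous, and
\begin{equation}\label{green}
\om_n=d^nT-dd^c(g\circ f^n).
\end{equation}
We set $T_n:=d^{-n}\om_n$. For a positive closed current $\Theta$, the product $\Theta\wedge T^j$ is well defined. It depends continuously on $\Theta$, has the same mass $\|\Theta\|$, and is the limit of $\Theta\wedge T_n^j$.

The sets $\supp T^j$ are totally invariant. If an open set $W$ meets $\JJ$, then $\bigcup_nf^n(W)$ is dense. It follows that a trapping region $U\neq\Pj^k$ satisfies $\overline U\cap\JJ=\emptyset$.

Until section 7, we set $\Lambda:=d^{1-k}f_*$, acting on functions and on $(1,1)$-currents. Thus $\Lambda u(y)=d^{1-k}\sum_{f(x)=y}u(x)$. This operator commutes with $dd^c$ and fixes $T$. If $S$ is a positive closed $(1,1)$-current, then $\Lambda S$ has the same mass as $S$, and
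\[ \supp\Lambda S=f(\supp S),\qquad f_*(S\wedge T^{k-1})=\Lambda S\wedge T^{k-1}. \]

A function $u$ is \emph{$T$-psh} if $u+g$ is $\om$-plurisubharmonic. Then $\Lambda u$ is also $T$-psh. Every positive closed $(1,1)$-current of mass one can be written $S=T+dd^cu$ with $u$ $T$-psh. If $S$ is invariant, then $\Lambda u-u$ is constant. Since $\Lambda1=d$, we can then normalize $u$ so that $\Lambda u=u$.

Every quasi-plurisubharmonic function $u$ satisfies, for $x\in\Pj^k$ and $r\leq1$,
\begin{equation}\label{logpole}
\frac1{\operatorname{vol}B(x,r)}\int_{B(x,r)}(-u)\,\om^k\leq c_u\Big(1+\log\frac1r\Big).
\end{equation}

We regularize currents by automorphisms, as in \cite{Di,T2}. The distance on $\Pj^k$ is the angle between lines. For a small square matrix $M$ of size $k+1$, let $\sigma_M$ be the automorphism induced by $I+M$. For small $\eta>0$, let $\rho_\eta$ be a smooth probability density on matrices which depends only on the Hilbert--Schmidt norm, and which is positive exactly when $\|M\|<\sin\eta$. We set
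\[ Q_\eta S:=\int\sigma_M^*S\;\rho_\eta(M)\,dM . \]
Positivity of currents is meant in the weak sense. A $(p,p)$-form is \emph{strictly positive} at a point if it is positive on every complex $p$-plane at that point.

\begin{lem}\label{reg}
Let $S$ be a positive closed current, and let $W$ be the open $\eta$-neighbourhood of $\supp S$.
\begin{enumerate}
\item $Q_\eta S$ is a smooth positive closed form, cohomologous to $S$ and supported in $\overline W$. For every current $R$ of order zero and mass norm $\|R\|$, we have $\|Q_\eta R\|_{C^1}\leq c_\eta\|R\|$.
\item $Q_\eta S$ is strictly positive on $W$.
\item If $S=T+dd^cu$, then $Q_\eta S=T+dd^cQ_\eta u$ for a continuous $T$-psh function $Q_\eta u$, which satisfies $Q_\eta u>u$ on $W$ and $Q_\eta u=u$ outside $W$.
\end{enumerate}
\end{lem}

\begin{proof}
For fixed $x$, the map $M\mapsto\sigma_M(x)$ is a submersion from $\{\rho_\eta>0\}$ onto $B(x,\eta)$. Hence $Q_\eta$ has a smooth kernel, which gives point 1.

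Let $\xi$ be a $p$-plane at $x$, where $(p,p)$ is the bidegree of $S$. The map $M\mapsto(\sigma_M)_*\xi$ is a submersion onto an open subset of the Grassmann bundle, which projects onto $B(x,\eta)$. A non-zero positive form cannot vanish on an open set of planes. So $Q_\eta S$ is positive on $\xi$ as soon as $S$ has mass in $B(x,\eta)$. That is point 2.

For point 3, the function $\tilde u(z):=(u+g)([z])+\log|z|$ is plurisubharmonic on $\C^{k+1}\setminus\{0\}$. We define $Q_\eta u$ as the function associated in the same way with $\int\tilde u(z+Mz)\rho_\eta(M)\,dM$. This is an average of $\tilde u$ against a radial density which is positive on the ball of centre $z$ and radius $|z|\sin\eta$. It is at least $\tilde u(z)$, with equality exactly when $\tilde u$ is pluriharmonic on that ball.
\end{proof}

\section{Proof of theorem A}

\subsection{Preliminaries}

Let $\CC$ be the compact set of positive closed $(1,1)$-currents of mass one supported in $\overline U$. We first reduce to the case where $\varphi$ is smooth and
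\begin{equation}\label{neg}
\int\varphi\,S\wedge T^{k-1}\leq-2\quad\text{for every } S\in\CC .
\end{equation}
Choose a smooth function $\psi\geq\varphi$ which still satisfies the hypothesis of the theorem. There exists $N$ such that $\int\psi_N\,S\wedge T^{k-1}<0$ for every $S\in\CC$. Otherwise, a cluster value of currents of the form $\frac1N\sum_{j<N}\Lambda^jS_N$, with $S_N\in\CC$, would be an element of $\II(U)$ violating the hypothesis. A large multiple $\varphi'$ of $\psi_N$ satisfies (\ref{neg}). Moreover $\varphi'_n$ is bounded below on $\{\varphi_n\geq0\}$, uniformly in $n$.

We therefore assume (\ref{neg}). Let $0\leq\chi\leq1$ be smooth, compactly supported in $U$ and equal to $1$ on $K$. Let $\gamma:=d^{1/4}$. For small $t>0$ we set
\[ \chi_n:=\chi\,e^{t\varphi_n/2},\qquad w_n:=\chi_n^2,\qquad\Omega_n:=\sum_{j=0}^n\gamma^{n-j}\om_j . \]
It suffices to prove that, for one value of $t$,
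\begin{equation}\label{goal}
\int w_n\,S\wedge(T+d^{-n}\Omega_n)^{k-1}\leq c\,\kappa^n .
\end{equation}
We take $t$ so small that $b:=e^{t\|\varphi\|_\infty}\leq\gamma^{1/4}$. Until the last step, the constants do not depend on $n$, $t$ or $S$.

We estimate the derivatives of the weight by means of the forms $\om_j$, in the spirit of \cite{BiD}. We have $\pm dd^c\varphi_n\leq c\,\Omega_n$. The Cauchy--Schwarz inequality with weights $\gamma^{n-j}$ gives $i\partial\varphi_n\wedge\bar\partial\varphi_n\leq c\,\Omega_n$. Using it again for the cross terms, we obtain for every smooth function $\psi$:
\begin{align}
i\partial\chi_n\wedge\bar\partial\chi_n&\leq c\,(t^2w_n\Omega_n+b^n\om),\label{d1}\\
\pm dd^cw_n&\leq c\,(t\,w_n\Omega_n+b^n\om),\label{d2}\\
\pm dd^c(w_n\,\psi\circ f^n)&\leq c_\psi(w_n\Omega_n+b^n\om).\label{d3}
\end{align}

\begin{lem}\label{compare}
Let $\Theta$ be a positive closed current of bidimension $(1,1)$, and set $[\Theta]_n:=\int w_nT\wedge\Theta+d^{-n/2}\|\Theta\|$. If $t$ is small enough, then for $m\geq n$ and $\psi$ smooth,
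\[ \int w_n\,d^{-n}\Omega_n\wedge\Theta\leq c\,[\Theta]_n,\qquad\Big|\int w_n\,\psi\circ f^n\,(T-T_m)\wedge\Theta\Big|\leq c_\psi\,d^{n-m}[\Theta]_n . \]
\end{lem}

\begin{proof}
Let $E_j:=\int w_j\Omega_j\wedge\Theta$, $E_{-1}:=0$ and $B_j:=\int w_jT\wedge\Theta$. By (\ref{green}), an integration by parts and (\ref{d2}),
\[ \int w_j\,\om_j\wedge\Theta\leq d^jB_j+c\,t\,E_j+c\,b^j\|\Theta\| . \]
We have $\Omega_j=\om_j+\gamma\Omega_{j-1}$ and $w_j\leq b\,w_{j-1}$. For small $t$ we deduce
\[ E_j\leq2d^jB_j+c\,b^j\|\Theta\|+\gamma^{3/2}E_{j-1}. \]
We iterate this inequality and use $B_j\leq b^{n-j}B_n$. Since $b\gamma^{3/2}\leq\gamma^2=d^{1/2}$, we get $E_n\leq c\,d^nB_n+c\,d^{n/2}\|\Theta\|$. That is the first estimate. The second one follows from it, from (\ref{d3}) and from $T-T_m=d^{-m}dd^c(g\circ f^m)$.
\end{proof}

Let $S$ be a positive closed $(1,1)$-current of mass one, and set $Z_n:=\int w_nS\wedge T^{k-1}$. Let each of $\alpha_1,\dots,\alpha_{k-1}$ be one of the currents $T$, $d^{-n}\Omega_n$ or $T_m$ with $m\geq n$. Their masses are bounded, and lemma \ref{compare} allows us to replace them by $T$ one at a time. Hence
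\begin{equation}\label{mixed}
\int w_n\,S\wedge\alpha_1\wedge\dots\wedge\alpha_{k-1}\leq c\,(Z_n+d^{-n/2}).
\end{equation}
Consider the positive current $R_n:=\Lambda^n(w_nS)$, which is supported in $\overline U$. We have
\[ \langle R_n,\psi\,T_\ell^{k-1}\rangle=\int w_n\,\psi\circ f^n\,S\wedge T_{n+\ell}^{k-1}. \]
We factor $T^{k-1}-T_{n+\ell}^{k-1}$ by $T-T_{n+\ell}$, and apply lemma \ref{compare} and (\ref{mixed}). This gives
\begin{equation}\label{approx}
\Big|\int w_n\,\psi\circ f^n\,S\wedge T^{k-1}-\langle R_n,\psi\,T_\ell^{k-1}\rangle\Big|\leq c_\psi\,d^{-\ell}(Z_n+d^{-n/2}).
\end{equation}

\subsection{Decay of $Z_n$}

\begin{lem}\label{step}
There exist $t_0$ and $n_0$, independent of $S$, with the following property. If $t\leq t_0$, $n\geq n_0$ and $Z_n\geq d^{-n/4}$, then
\[ \int w_n\,\varphi\circ f^n\,S\wedge T^{k-1}\leq-Z_n . \]
\end{lem}

\begin{proof}
Assume that this fails along a sequence of triples $(t,n,S)$ with $t\to0$ and $n\to\infty$. By (\ref{mixed}), the currents $R_n/Z_n$ have bounded mass. We may assume that they converge to a positive current $R$ supported in $\overline U$.

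We show that $R$ is closed by the argument of Bedford and Smillie \cite{BS}. Let $\beta$ be a smooth $(k-2,k-1)$-form. Since $\partial w_n=2\chi_n\partial\chi_n$, the Cauchy--Schwarz inequality gives
\[ |\langle\partial R_n,\beta\rangle|^2\leq c_\beta\,d^{-2(k-1)n}\int i\partial\chi_n\wedge\bar\partial\chi_n\wedge S\wedge\om_n^{k-2}\cdot\int w_nS\wedge\om_n^{k-1}. \]
By (\ref{d1}) and (\ref{mixed}), this is at most $c_\beta(t^2Z_n+d^{-n/2})Z_n=o(Z_n^2)$. So $R$ is closed.

Now divide (\ref{approx}) by $Z_n$, pass to the limit along the sequence, and then let $\ell\to\infty$. For $\psi=1$ we find $\|R\|=1$, so that $R\in\CC$. For $\psi=\varphi$ we find $\int\varphi\,R\wedge T^{k-1}\geq-1$. That contradicts (\ref{neg}).
\end{proof}

Fix a small $t\leq t_0$, and set $\kappa:=1-t/2\geq d^{-1/4}$. We have $w_{n+1}=w_ne^{t\varphi\circ f^n}$. Let $n\geq n_0$. If $Z_n\geq d^{-n/4}$, lemma \ref{step} gives
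\[ Z_{n+1}\leq(1-t+c\,t^2)Z_n\leq\kappa Z_n . \]
Otherwise $Z_{n+1}\leq b\,d^{-n/4}\leq b\,\kappa^n$. By induction $Z_n\leq c\,\kappa^n$, and (\ref{goal}) follows from (\ref{mixed}). \qed

\section{Proof of theorem B}

\subsection{Preliminaries}

Let $X$ be a compact set disjoint from $\JJ$. We denote by $\widehat X$ the union of $X$ and of the components of $\Pj^k\setminus X$ which do not meet $\JJ$. This set is compact and disjoint from $\JJ$, and its boundary is contained in $X$. The operation $X\mapsto\widehat X$ is increasing and idempotent. We also have
\begin{equation}\label{fill}
f(\widehat X)\subset\widehat{f(X)} .
\end{equation}
Indeed, let $W$ be a component of $\Pj^k\setminus f(X)$ which meets $\JJ$. Every component of $f^{-1}(W)$ is mapped onto $W$. So it meets $\JJ$ and avoids $X$, hence it avoids $\widehat X$.

Let $F$ be the set obtained by applying this operation to $\overline U$. Since $f(\overline U)\subset U$, it follows from (\ref{fill}) that $\widehat{f(F)}\subset\Int F$. Thus $U':=\Int F$ is a trapping region which contains $U$.

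\subsection{Proof of point 1}

If $\II(U')$ is empty, we take $D=E=\emptyset$. Otherwise, a convex combination of a dense sequence gives $S_0\in\II(U')$ whose support contains the support of every element of $\II(U')$. We write $S_0=T+dd^cu_0$ with $\Lambda u_0=u_0$.

\begin{lem}\label{drift}
There exist a compact set $E=\widehat E$ containing $\supp S_0$, an open set $D$ with $E\subset D\subset F$ and $f(\overline D)\subset E$, a $T$-psh function $v\geq u_0$ and a constant $a>0$ such that
\[ v\geq\Lambda v+a\,\mathbf 1_D . \]
\end{lem}

\begin{proof}
Let $\mathcal F$ be the family of $T$-psh functions which are at most $u_0$ outside $F$. It contains $u_0$. It is uniformly bounded above, because $\Pj^k\setminus F$ is a non-empty open set. Let $v$ be the upper semicontinuous regularization of its supremum. Then $v$ is $T$-psh, $v\geq u_0$, and $v=u_0$ outside $F$. Let $X\subset F$ be the support of $T+dd^cv$.

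On a component of $\Pj^k\setminus X$ which meets $\JJ$, the function $u_0-v$ is plurisubharmonic and non-positive, and it vanishes near $\JJ$. By the maximum principle it vanishes identically. Hence
\begin{equation}\label{outside}
v=u_0>-\infty\ \text{ outside }\widehat X,\qquad\supp S_0\subset\widehat X .
\end{equation}

Let $v_1:=\Lambda v$. We have $v_1\geq u_0$, with equality outside $f(F)$. The current $T+dd^cv_1$ has support $f(X)$. We set $E:=\widehat{f(X)}$, which is contained in $\Int F$.

Choose $\eta$ such that the $\eta$-neighbourhood of $f(X)$ lies in $F$. By lemma \ref{reg}, $Q_\eta v_1$ belongs to $\mathcal F$. Moreover $Q_\eta v_1-v_1$ is non-negative, lower semicontinuous, and positive on $f(X)$. So there exist $a>0$ and an open neighbourhood $N\subset F$ of $f(X)$ on which $Q_\eta v_1\geq v_1+a$. Define
\[ v':=\max(Q_\eta v_1,\,v_1+a)\ \text{ on }E,\qquad v':=Q_\eta v_1\ \text{ outside }E . \]
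Since $\partial E\subset f(X)\subset N$, we have $v'=Q_\eta v_1$ near $\partial E$. Thus $v'$ is $T$-psh and belongs to $\mathcal F$. With the open set $D:=N\cup E$, we obtain
\[ v\geq v'\geq v_1+a\,\mathbf 1_D . \]

In particular $v\geq u_0+a$ on $D$, so $D\subset\widehat X$ by (\ref{outside}). Now (\ref{fill}) gives $f(\overline D)\subset f(\widehat X)\subset E$. It also gives $\supp S_0=f(\supp S_0)\subset E$.
\end{proof}

We iterate the inequality of the lemma and use $\Lambda^Nv\geq\Lambda^Nu_0=u_0$. This yields, for every $N$,
\[ u_0+a\sum_{n<N}\Lambda^n\mathbf 1_D\leq v\leq\sup v . \]
Point 1 follows with $u:=(u_0+g-c)/a$, for a large constant $c$.

\subsection{Proof of point 2}

Let $O:=\Pj^k\setminus E$. It contains the compact set $\Pj^k\setminus D$, and each of its components meets $\JJ$. Let $\varphi$ be a continuous function equal to $-1$ on $E$ and to $0$ outside $D$. It satisfies the hypothesis of theorem A for the trapping region $U'$. If $f^n(x)\in O$, then $x,\dots,f^{n-1}(x)$ lie outside $D$, and so $\varphi_n(x)=0$.

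Let $\chi\geq\mathbf 1_K$ be a smooth function with compact support $K'\subset U'$, and set $\theta_n:=\Lambda^n\chi$. We have $\pm dd^c\theta_n\leq c\,\Lambda^n(\mathbf 1_{K'}\om)$. By theorem A, the mass of $dd^c\theta_n$ on $O$ is at most
\[ c\int_{K'\cap f^{-n}(O)}\om\wedge T_n^{k-1}\leq c\,\kappa^n . \]

Let $O'$ be the open set of points of $O$ which have a neighbourhood on which the integral of $\theta_n$ is $O(\kappa^n)$. It contains $\JJ$, since $\theta_n$ vanishes outside $F$. By Jensen's formula, the means of $\theta_n$ over two fixed concentric coordinate balls, relatively compact in $O$, differ by $O(\kappa^n)$. As $\theta_n\geq0$, it follows that $O'$ is closed in $O$. Hence $O'=O$, and any neighbourhood $V\Subset O$ of $\Pj^k\setminus D$ is suitable. \qed

\section{Proof of theorem C}

\subsection{The smallest exponent is negative}

We assume that $h_\nu(f)\geq\log d^{k-1}$ and $\lambda_k(\nu)\geq0$, and we look for a contradiction. Let $(\hat f,\hat\nu)$ be the natural extension. Its points are the orbits $\hat x=(x_n)_{n\in\mathbb Z}$. The following lemma is the usual construction of inverse branches \cite{BD1}, with zero exponents allowed.

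\begin{lem}\label{branch}
Let $\eps,\delta>0$. For $\hat\nu$-almost every $\hat x$ there exists $r(\hat x)>0$ with the following property. For every $n\geq0$, $f^n$ has an inverse branch on $B(x_0,r(\hat x)e^{-\eps n})$ which sends $x_0$ to $x_{-n}$ and takes its values in $B(x_{-n},\delta)$.
\end{lem}

\begin{proof}
The exponents are finite, so $\log\|(Df)^{-1}\|$ is $\nu$-integrable. Let $\eps':=\eps/3$. Pesin's reduction gives norms on the tangent spaces, depending on $\hat x$, in which $(Df)^{-1}$ has norm at most $e^{\eps'}$. They dominate the Fubini--Study norm and are comparable to it up to a tempered factor.

The inverse function theorem then provides a measurable function $0<\ell\leq\delta$, with $\ell\circ\hat f^{-1}\geq e^{-\eps'}\ell$, which has the following property. In the exponential charts and for these norms, the inverse branch sending $x_0$ to $x_{-1}$ is defined and $e^{2\eps'}$-Lipschitz on the ball of radius $\ell(\hat x)$. The ball of radius $\ell(\hat x)e^{-3\eps'n}$ can thus be pulled back $n$ times, and its $j$-th pullback lies in the ball of radius $\ell(\hat f^{-j}\hat x)$.
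\end{proof}

Let $D$ be given by theorem B. By ergodicity, $\nu(D)$ is $0$ or $1$. In the second case $\supp\nu\subset f(\overline D)\subset D$. We fix $\delta$ such that the closed $\delta$-neighbourhood $K$ of $\supp\nu$ lies in $U$, and also in $D$ when $\nu(D)=1$.

Let $\eps>0$ be small. We choose $r_0>0$ such that $G:=\{r\geq r_0\}$ satisfies $\hat\nu(G)\geq1/2$. Let $N_n(x)$ be the number of distinct points $x_{-n}$, when $\hat x$ ranges over the orbits in $G$ with $x_0=x$. Distinct inverse branches on a ball take distinct values at every point. Hence
\begin{equation}\label{count}
N_n(x)\leq\Card(f^{-n}(y)\cap K)\quad\text{for every } y\in B(x,r_0e^{-\eps n}).
\end{equation}
We claim that, for every $x\in\supp\nu$ and every $N$,
\begin{equation}\label{upper}
\sum_{n=0}^Nd^{-(k-1)n}N_n(x)\leq c_u\,\eps N+c_\eps ,
\end{equation}
where $c_u$ is the constant of (\ref{logpole}), which does not depend on $\eps$.

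If $\nu(D)=1$, we average point 1 of theorem B over $B(x,r_0e^{-\eps N})$, and we use (\ref{count}) and (\ref{logpole}). If $\nu(D)=0$, we may assume that $B(x,r_0)\subset V$. Point 2 of theorem B and (\ref{count}) then give $d^{-(k-1)n}N_n(x)\leq c_\eps e^{2k\eps n}\kappa^n$, which is summable for small $\eps$. The claim is proved.

We now bound the same sum from below. We disintegrate $\nu$ along the fibres of $f$, and let $p(x)$ be the conditional mass of $x$ in its fibre. The number $-\int\log p\,d\nu\leq\log d^k$ is the \emph{folding entropy} of $\nu$. Ruelle's inequality of folding type states that $h_\nu(f)$ is at most the folding entropy plus the sum of the absolute values of the negative real exponents. It was proved by Liu \cite{L} under a condition on the critical set, and by Liao and Wang \cite{LW} for every $C^{1+\alpha}$ map of a compact manifold. Here there is no negative exponent. So the integrable function
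\[ X(\hat x):=-\log p(x_{-1})-\log d^{k-1} \]
satisfies $\int X\,d\hat\nu\geq0$. We set $X_n:=\sum_{j<n}X\circ\hat f^{-j}$.

Given $x_0$, the conditional probability of $(x_{-1},\dots,x_{-n})$ is $p(x_{-1})\cdots p(x_{-n})$, which equals $d^{-(k-1)n}e^{-X_n}$. Consequently, the conditional expectation of $\mathbf 1_Ge^{X_n}$ given $x_0$ is at most $d^{-(k-1)n}N_n(x_0)$. By (\ref{upper}) and Abel summation, we get for every $\beta>0$
\begin{equation}\label{abel}
\sum_{n\geq0}\int_Ge^{X_n-\beta n}\,d\hat\nu\leq\frac{c_u\eps}\beta+c_\eps .
\end{equation}

Let $0=n_0<n_1<\dots$ be the return times to $G$ under $\hat f^{-1}$. Kac's formula gives
\[ \int_Gn_j\,d\hat\nu=j,\qquad\int_GX_{n_j}\,d\hat\nu=j\int X\,d\hat\nu\geq0 . \]
By Jensen's inequality on $G$, we deduce $\int_Ge^{X_{n_j}-\beta n_j}d\hat\nu\geq\frac12e^{-2\beta j}$. The left-hand side of (\ref{abel}) is therefore at least
\[ \frac12\sum_{j\geq0}e^{-2\beta j}\geq\frac1{4\beta}. \]
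Letting $\beta\to0$, we obtain $c_u\eps\geq1/4$. This is false for small $\eps$. Hence $\lambda_k(\nu)<0$.

\subsection{Identification of the measure}

Assume that $\nu$ does not belong to the compact convex set $\{S\wedge T^{k-1},\ S\in\II(U)\}$. By the Hahn--Banach theorem, there exists a function $\varphi$ satisfying the hypothesis of theorem A and such that $m:=\int\varphi\,d\nu>0$. Let $K\subset U$ be a compact neighbourhood of $A$, and let $\kappa$ be given by theorem A. We show that $h_\nu(f)\leq\log(\kappa\,d^{k-1})$, which is a contradiction. We follow the slicing method of \cite{dT2,Du}.

Let $B_n(x,\delta)$ denote the Bowen balls, and fix $\eps>0$. By the theorems of Brin--Katok \cite{BK} and Birkhoff, there exist an arbitrarily small $\delta>0$ and a set $Y\subset A$ of positive measure such that, for every $x\in Y$ and every $n$ larger than a constant,
\[ \nu(B_n(x,5\delta))\leq e^{-n(h_\nu(f)-\eps)},\qquad\varphi_n(x)\geq nm/2 . \]
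For small $\delta$, the ball $B_n(x,2\delta)$ is then contained in $K\cap\{\varphi_n\geq0\}$.

Let $W(x)$ be the set of points whose whole forward orbit stays $\delta$-close to that of $x$. Since $\lambda_k(\nu)<0$, the stable manifold theorem for maps \cite{RS} applies. It shows that, for almost every $x$, the set $W(x)$ contains a $C^1$ submanifold through $x$ whose tangent space at $x$ is complex and non-zero. So $W(x)$ meets a non-empty open set of hyperplanes. We reduce $Y$ so that, for $x\in Y$, the hyperplanes meeting $W(x)$ have measure at least a fixed $c>0$ for the unitarily invariant probability measure.

Let $Y_n$ be a maximal $(n,4\delta)$-separated subset of $Y$. We have $\Card Y_n\geq\nu(Y)\,e^{n(h_\nu(f)-\eps)}$, and the balls $B_n(x,2\delta)$, $x\in Y_n$, are disjoint. Let $H$ be a hyperplane meeting $W(x)$. We apply Lelong's inequality to the graph $\{(z,f(z),\dots,f^{n-1}(z)),\ z\in H\}$, as in \cite{G}. It gives
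\[ \int_{H\cap B_n(x,2\delta)}\Big(\sum_{j<n}\om_j\Big)^{k-1}\geq c_\delta>0 . \]
We sum over $x\in Y_n$ and average over $H$. By theorem A, we obtain $\Card Y_n\leq c\,(\kappa\,d^{k-1})^n$. Since $\eps$ is arbitrary, the proof is complete. \qed

\section{Proof of theorem D}

\subsection{Preliminaries}

In this section $\Lambda:=d^{-s}f_*$ acts on currents of bidimension $(s,s)$. It is continuous, and it preserves the mass of the positive closed ones. Let $D$ be a trapping region with $\overline D\cap\supp T^{s+1}=\emptyset$, and set
\[ m_n(W):=d^{-sn}\int_W\om_n^{s+1}\wedge\om^{k-s-1}. \]
We take $\eta$ small enough that the $3\eta$-neighbourhood of $f(\overline D)$ lies in $D$, and we write $Q:=Q_\eta$. Let $\CC$ be the set of positive closed currents of bidimension $(s,s)$ and mass one supported in $f(\overline D)$. It is stable under $P:=\Lambda Q$, and it contains the invariant currents of mass one supported in $D$.

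A regularization of $T^{s+1}$ at a small scale is a smooth form which vanishes on $D$ and is cohomologous to $\om^{s+1}$. So there exists a smooth real $(s,s)$-form $\phi$ such that $dd^c\phi=\om^{s+1}$ on $D$. Such forms, and the plurisubharmonic functions which they define on families of currents, come from \cite{Di,T2}. We need two-sided estimates for them.

\begin{lem}\label{gain}
Let $S\in\CC$, and let $W$ be the $\eta/4$-neighbourhood of $\supp S$.
\begin{enumerate}
\item We have $\langle\Lambda^n(QS-S),\phi\rangle\geq c\,m_n(W)$, with $c>0$ independent of $n$.
\item For every smooth $(s,s)$-form $\psi$,
\[ |\langle\Lambda^n(QS-S),\psi\rangle|\leq c_\psi\big(n\,m_n(D)+2^{-n}\big). \]
\end{enumerate}
\end{lem}

\begin{proof}
Consider the smooth function $\Phi(M):=\langle\Lambda^n\sigma_M^*S,\phi\rangle$ on the ball $\|M\|<\sin3\eta$. We have
\[ \langle\Lambda^n(QS-S),\phi\rangle=\int\Phi\,\rho_\eta\,dM-\Phi(0). \]
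The current $\sigma_M^*S$ is closed and supported in $D$, where $dd^c(f^n)^*\phi=\om_n^{s+1}$. So the Levi form of $\Phi$ in a given direction is the pairing of $\sigma_M^*S$ with the contraction of $d^{-sn}\om_n^{s+1}$ by $i\xi\wedge\bar\xi$. Here $\xi$ is the holomorphic vector field obtained by differentiating $\sigma_M^{-1}$ in that direction. In particular $\Phi$ is plurisubharmonic.

These vector fields span every tangent space. Hence the Laplacian $\Delta\Phi(M)$ is comparable to $\langle\sigma_M^*S,\Xi_n\rangle$, where $\Xi_n$ is the contraction of $d^{-sn}\om_n^{s+1}$ by the metric. This form is strongly positive, and $\Xi_n\wedge\om^{k-s}$ is a constant multiple of $d^{-sn}\om_n^{s+1}\wedge\om^{k-s-1}$. By lemma \ref{reg}, we get
\[ \int\Delta\Phi\,\rho_{\eta/2}\,dM\geq c\,m_n(W),\qquad\int\Delta\Phi\,\rho_{2\eta}\,dM\leq c\,m_n(D). \]
The first inequality and Jensen's formula give point 1.

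Let $\overline\Phi(r)$ be the mean of $\Phi$ on the sphere of radius $r$. It is an increasing convex function of $\log r$. By the second inequality, its slope is at most $c\,m_n(D)$ for $r\leq\sin\eta$. On the other hand $\Phi$ is $c\,L^n$-Lipschitz, for some $L\geq1$ depending only on $f$. With $r:=(2L)^{-n}\sin\eta$, we obtain
\[ \overline\Phi(\sin\eta)-\Phi(0)\leq c\,m_n(D)\log(2L)^n+c\,L^nr . \]
This is point 2 for $\psi=\phi$.

For a real form $\psi$, the forms $dd^c(c_\psi\phi\pm\psi)$ are strongly positive on $D$ when $c_\psi$ is large. The submean inequality for the associated functions gives
\[ |\langle\Lambda^n(QS-S),\psi\rangle|\leq c_\psi\langle\Lambda^n(QS-S),\phi\rangle , \]
which completes the proof.
\end{proof}

\subsection{Proof of point 1}

By (\ref{summ}), there is a sequence $n_i\to\infty$ with $n_i\,m_{n_i}(D)\to0$. Lemma \ref{gain} gives $\Lambda^{n_i}(QS-S)\to0$ for every $S\in\CC$. If $S$ is invariant, an induction on $j$ using the continuity of $\Lambda$ yields
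\begin{equation}\label{back}
\Lambda^{n_i}QP^jS\longrightarrow S\quad\text{for every } j\geq0 .
\end{equation}
The same holds with $\eta$ replaced by any smaller number.

Let $\mathcal V$ be the real span of the invariant currents supported in $D$, and let $R\in\mathcal V$. We have $\pm QR\leq c\,\|QR\|_{C^0}\,\om^{k-s}$, and $\Lambda^n\om^{k-s}$ has mass one. So (\ref{back}) and lemma \ref{reg} give
\[ \|R\|\leq c\,\|QR\|_{C^0},\qquad\|QR\|_{C^1}\leq c\,\|R\| . \]
Thus $Q$ is injective on $\mathcal V$, and the $C^0$ and $C^1$ norms are equivalent on $Q(\mathcal V)$. By the theorems of Ascoli and Riesz, $\mathcal V$ has finite dimension.

Now let $X$ be a chain transitive compact set which contains the support of a non-zero invariant current supported in $D$. An $\eta$-chain starting in $D$ stays in $D$, so $X\subset D$. The invariant currents of mass one supported in $X$ form a compact convex set. Let $S$ be an extreme point of that set and $S'$ any of its elements.

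The form $QP^jS$ is strictly positive on the $\eta$-neighbourhood $W_j$ of $\supp P^jS$, and $\supp P^{j+1}S$ contains $f(W_j)$. Hence $W_j$ contains the endpoints of all $\eta$-chains of length $j$ starting in $\supp S$. By compactness, some finite sum $\Sigma:=\sum_{j\leq\ell}QP^jS$ is strictly positive on a neighbourhood of $X$. For small $\eta'$ we then have $Q_{\eta'}S'\leq c\,\Sigma$. We apply $\Lambda^{n_i}$ and use (\ref{back}) to get $S'\leq c\,(\ell+1)S$. Since $S$ is extreme, $S'=S$.

\subsection{Proof of point 2}

Let $A$ be an attractor of dimension $s$, and let $D$ be one of its trapping regions. We have $\overline D\cap\supp T^{s+1}=\emptyset$, because orbits in $\overline D$ accumulate on $A$ and $\supp T^{s+1}$ is closed and invariant. The compact convex set $\CC$ is not empty \cite{T2}. So it contains a fixed point $S$ of the continuous affine map $P$.

Let $W$ be the $\eta$-neighbourhood of $\supp S$. As above $f(W)\subset\supp S$, so an $\eta$-chain starting in $W$ stays in $W$. The orbits starting in $\supp S$ accumulate on $A$, hence $W$ meets $A$. By chain transitivity $A\subset W$, and therefore $A=f(A)\subset\supp S$.

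Let $W'$ be the $\eta/4$-neighbourhood of $A$. Since $S=\Lambda QS$, lemma \ref{gain} gives
\[ c\,m_n(W')\leq\langle\Lambda^nQS,\phi\rangle-\langle\Lambda^{n+1}QS,\phi\rangle . \]
The currents $\Lambda^nQS$ have mass one, so the partial sums of the right-hand side are bounded. Hence $\sum_nm_n(W')<\infty$. For large $N$, the set $f^N(D)$ is a trapping region for $A$ contained in $W'$, and it satisfies (\ref{summ}). \qed

\begin{thebibliography}{BD2}
\small
\bibitem[BS]{BS} E. Bedford, J. Smillie, \emph{Polynomial diffeomorphisms of $\C^2$, III}, Math. Ann. 294 (1992).
\bibitem[BiD]{BiD} F. Bianchi, T.-C. Dinh, \emph{Equilibrium states of endomorphisms of $\mathbb P^k$ I: existence and properties}, J. Math. Pures Appl. 172 (2023).
\bibitem[BH]{BH} F. Bianchi, Y. M. He, \emph{Large entropy implies H\"older regularity on large sets}, arXiv:2611.23490.
\bibitem[BD1]{BD1} J.-Y. Briend, J. Duval, \emph{Exposants de Liapounoff et distribution des points p\'eriodiques d'un endomorphisme de $\Pj^k$}, Acta Math. 182 (1999).
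\bibitem[BD2]{BD2} J.-Y. Briend, J. Duval, \emph{Deux caract\'erisations de la mesure d'\'equilibre d'un endomorphisme de $\mathbb P^k(\C)$}, Publ. Math. IH\'ES 93 (2001).
\bibitem[BK]{BK} M. Brin, A. Katok, \emph{On local entropy}, Lecture Notes in Math. 1007 (1983).
\bibitem[Da1]{Da1} S. Daurat, \emph{On the size of attractors in $\mathbb P^k$}, Math. Z. 277 (2014).
\bibitem[Da2]{Da2} S. Daurat, \emph{Hyperbolic saddle measures and laminarity for holomorphic endomorphisms of $\mathbb P^2\C$}, arXiv:1603.08036.
\bibitem[DT]{DT} S. Daurat, J. Taflin, \emph{Codimension one attracting sets in $\mathbb P^k(\C)$}, Ergodic Theory Dynam. Systems 38 (2018).
\bibitem[dT1]{dT1} H. de Th\'elin, \emph{Sur la construction de mesures selles}, Ann. Inst. Fourier 56 (2006).
\bibitem[dT2]{dT2} H. de Th\'elin, \emph{Sur les exposants de Lyapounov des applications m\'eromorphes}, Invent. Math. 172 (2008).
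\bibitem[Di]{Di} T.-C. Dinh, \emph{Attracting current and equilibrium measure for attractors on $\mathbb P^k$}, J. Geom. Anal. 17 (2007).
\bibitem[DS]{DS} T.-C. Dinh, N. Sibony, \emph{Dynamics in several complex variables: endomorphisms of projective spaces and polynomial-like mappings}, Lecture Notes in Math. 1998 (2010).
\bibitem[Du]{Du} C. Dupont, \emph{Large entropy measures for endomorphisms of $\Pj^k$}, Israel J. Math. 192 (2012), arXiv:0911.4675.
\bibitem[FS]{FS} J. E. Forn\ae ss, N. Sibony, \emph{Dynamics of $\mathbb P^2$ (examples)}, Contemp. Math. 269 (2001).
\bibitem[FW]{FW} J. E. Forn\ae ss, B. Weickert, \emph{Attractors in $\mathbb P^2$}, Math. Sci. Res. Inst. Publ. 37 (1999).
\bibitem[G]{G} M. Gromov, \emph{On the entropy of holomorphic maps}, Enseign. Math. 49 (2003).
\bibitem[JW]{JW} M. Jonsson, B. Weickert, \emph{A nonalgebraic attractor in $\mathbb P^2$}, Proc. Amer. Math. Soc. 128 (2000).
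\bibitem[LW]{LW} G. Liao, S. Wang, \emph{Ruelle inequality of folding type for $C^{1+\alpha}$ maps}, Math. Z. 290 (2018).
\bibitem[L]{L} P.-D. Liu, \emph{Ruelle inequality relating entropy, folding entropy and negative Lyapunov exponents}, Comm. Math. Phys. 240 (2003).
\bibitem[N]{N} S. Newhouse, \emph{Continuity properties of entropy}, Ann. of Math. 129 (1989).
\bibitem[RS]{RS} D. Ruelle, M. Shub, \emph{Stable manifolds for maps}, Lecture Notes in Math. 819 (1980).
\bibitem[T1]{T1} J. Taflin, \emph{Speed of convergence towards attracting sets for endomorphisms of $\mathbb P^k$}, Indiana Univ. Math. J. 62 (2013).
\bibitem[T2]{T2} J. Taflin, \emph{Attracting currents and equilibrium measures for quasi-attractors of $\mathbb P^k$}, Invent. Math. 213 (2018).
\bibitem[UZ]{UZ} M. Urba\'nski, A. Zdunik, \emph{Equilibrium measures for holomorphic endomorphisms of complex projective spaces}, Fund. Math. 220 (2013).
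\end{thebibliography}

\end{document}
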